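\documentclass[twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Proposition}[theorem]{Proposition}
\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem{Definition}[theorem]{Definition}

\newcommand{\cO}{{\mathcal O}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\U}{\mathbb U}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Fujita's spectrum conjecture in large characteristic]{Fujita's spectrum conjecture for smooth projective varieties in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective variety of dimension $n$ over an algebraically closed field of characteristic $p$, and let $L$ be an ample divisor on $X$. Denote by $a(X,L)$ the least $t$ such that $K_X+tL$ is pseudo-effective.

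We prove that the values $a(X,L)\ge\eta>0$ lie in a finite set of rational numbers depending only on $n$ and $\eta$, as soon as $p$ is large in terms of $n$ and $\eta$.

We then show that, under the same assumptions, $K_X+a(X,L)L$ has an effective multiple and $X$ is separably uniruled.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety of dimension $n$ over an algebraically closed field $k$, and let $L$ be an ample Cartier divisor on $X$.

Adjunction theory attaches two numbers to the pair $(X,L)$. One is the nef value, the least $t$ such that $K_X+tL$ is nef. The other is the \emph{pseudo-effective threshold}
$$
a(X,L):=\inf\{t\in\R : K_X+tL \text{ is pseudo-effective}\},
$$
whose opposite is Fujita's Kodaira energy. Mori's Cone Theorem holds in every characteristic (see Theorem 1.24 in \cite{KM}), and it shows that a positive nef value is a fraction with numerator at most $n+1$. Thus only finitely many nef values exceed a given $\eta>0$. Fujita's \emph{spectrum conjecture} \cite{Fu92,Fu96} predicts the same finiteness for $a(X,L)$.

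In characteristic zero a positive threshold is rational by \cite{BCHM}, and the conjecture was proved by Di Cerbo \cite{DC}; see \cite{HL} for a generalization. The method is to run a Minimal Model Program and to apply boundedness results to the singular Fano varieties which appear at the end. In positive characteristic the threshold has been studied in connection with Manin's conjecture, for instance in \cite{BLRT}. For threefolds one has Mori fibre spaces when $p>5$ \cite{BW}, and boundedness results for Fano varieties when $p$ is large \cite{Sa,Ji}. We know of no finiteness result for $a(X,L)$ in positive characteristic and arbitrary dimension.

\medskip
Our main purpose is to prove the conjecture in every dimension when the characteristic is large.

\begin{theorem}\label{main}
Let $n$ be a positive integer and let $\eta>0$. There are an integer $p_0$ and a finite set $S\subset\Q$, depending only on $n$ and $\eta$, with the following property. Let $X$ be a smooth projective variety of dimension $n$ over an algebraically closed field of characteristic $p\ge p_0$, and let $L$ be an ample Cartier divisor on $X$. If $a(X,L)\ge\eta$, then $a(X,L)\in S$.
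\end{theorem}

The pairs $(X,L)$ in the Theorem do not form a bounded family, so the statement does not follow from its characteristic zero version by spreading out. The bound $p_0$ is not effective, and our method says nothing about the primes $p<p_0$.

The proof uses neither resolution of singularities nor minimal models in characteristic $p$. We first replace $L$ by a very ample adjoint divisor $A$. Then we show that the directions in which $A$ has bounded local positivity are tangent to the fibres of a \emph{separable} rational fibration $X\dashrightarrow Z$. The fibres have bounded degree, hence they can be compared with a variety in characteristic zero. The base is unbounded, but its Chow polarization has a very large Seshadri constant. This allows us to lift adjoint sections from the fibres to $X$, and to conclude that $X$ and the fibres have the same threshold.

Differentiating sections in order to study base loci goes back to Demailly \cite{De} and to Ein, K\"uchle and Lazarsfeld \cite{EKL}. In characteristic zero, fibrations produced by small Seshadri constants are studied in \cite{HK}, and the base loci that we use are those of \cite{AI}. Estimates for Hasse derivatives similar to Lemma \ref{Hasse} are used in \cite{Ji}.

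\medskip
The same fibration gives more information on the varieties involved. We call a $\Q$-divisor \emph{$\Q$-effective} if a positive multiple of it has a non-zero section.

\begin{theorem}\label{second}
In Theorem \ref{main} the integer $p_0$ can be chosen so that, whenever $a(X,L)\ge\eta$, the following hold.
\begin{enumerate}
\item The divisor $K_X+a(X,L)L$ is $\Q$-effective.
\item The variety $X$ is separably uniruled.
\end{enumerate}
\end{theorem}

\section{Base loci}\label{baseloci}

In this section $k$ is an algebraically closed field of any characteristic $p>0$. We write $\epsilon(M;x)$ for the Seshadri constant of an ample divisor $M$ at a smooth point $x$, that is, the infimum of $M\cdot C/\mult_xC$ over the curves $C$ through $x$. If $\epsilon(M;x)>N$ for an integer $N$, then $lM$ separates $lN$-jets at $x$ for all large $l$; the proof of \cite[Theorem 5.1.17]{Laz} works in any characteristic.

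\begin{theorem}[{\cite[Corollary 3.2]{MS}}]\label{MS}
Let $M$ be an ample divisor on a smooth projective variety $X$ of dimension $n$ over $k$. If $\epsilon(M;x)>n$ for all $x$, then $K_X+M$ is base point free. If $\epsilon(M;x)>2n$ for all $x$, then $K_X+M$ is very ample.
\end{theorem}

\begin{Definition}
A pair $(X,A)$ is \emph{admissible} if $X$ is a smooth projective variety of dimension $n$, $A$ is very ample and $A-K_X$ is ample. We then set $R_j=H^0(X,jA)$. For a closed point $x$ and a positive integer $\delta$ we define
$$
V_j(\delta,x)=\{s\in R_j:\ord_xs\ge\delta j\},\qquad B_\delta(x)=\bigcap_{j\ge1}\Bs V_j(\delta,x),
$$
and we put $c(\delta)=1+(4n+8)\delta$.
\end{Definition}

The closed sets $B_\delta(x)$ contain $x$ and increase with $\delta$, and $B_\delta(x)=\Bs V_l(\delta,x)$ if $l$ is divisible enough. Degrees of subvarieties are taken with respect to $A$. Theorem \ref{MS}, applied to $M=(n+1)A+2(A-K_X)$, shows that
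\begin{equation}\label{free}
(n+3)A-K_X\ \text{ is base point free.}
\end{equation}

We begin with a bound for the poles of derivatives.

\begin{Lemma}\label{Hasse}
Let $V\to T$ be a smooth morphism of varieties of relative dimension $n$, in any characteristic. Let $s_0,\dots,s_n$ be sections of a line bundle $M$ on $V$ with $s_0\neq0$, and set $y_i=s_i/s_0$. Assume that the section $J=s_0^{n+1}dy_1\wedge\dots\wedge dy_n$ of $\omega_{V/T}\otimes M^{n+1}$ is not zero, and let $D^\alpha$ be the Hasse derivatives over $T$ with respect to $y_1,\dots,y_n$. Then for every $s\in H^0(V,M^j)$ the section
$$
J^{2|\alpha|}\,s_0^j\,D^\alpha(s/s_0^j)
$$
is regular.
\end{Lemma}

\begin{proof}
We regard $s_i$ and $s$ as functions on the total space of $M^{-1}$ minus the zero section. Locally on this space choose \'etale coordinates over $T$. The Jacobian matrix $\mathsf M$ of $(s_0,\dots,s_n)$ has determinant $J$, up to a unit.

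An increment $\tau$ of the coordinates produces an increment $\mathsf M\tau+Q(\tau)$ of $(s_0,\dots,s_n)$, where $Q$ is a vector of power series of order at least two with regular coefficients. Put $\tau=J\tau'$. The equation $\mathsf M\tau+Q(\tau)=J^2u$ becomes
$$
\tau'=J\,\mathsf M^{-1}\bigl(u-J^{-2}Q(J\tau')\bigr).
$$
Solving recursively, $\tau'$ is a power series in $u=(u_0,\dots,u_n)$ with regular coefficients. The same is therefore true for the Taylor expansion of $s$ in $u$. Its coefficient of $u_1^{\alpha_1}\cdots u_n^{\alpha_n}$ is $J^{2|\alpha|}s_0^{j-|\alpha|}D^\alpha(s/s_0^j)$.
\end{proof}

In the next three lemmata $(X,A)$ is an admissible pair.

\begin{Lemma}\label{order}
Let $Y\subset B_\delta(x)$ be an irreducible subvariety containing $x$. Then every non-zero $s\in R_j$ satisfies
$$
\ord_xs\le\delta j+c(\delta)\ord_Ys.
$$
\end{Lemma}

\begin{proof}
Choose $s_0,\dots,s_n\in R_1$ such that $s_0$ and $J$ do not vanish at $x$. By \eqref{free} there is a section $g$ of $(n+3)A-K_X$ with $g(x)\ne0$; note that $gJ\in R_{2n+4}$.

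Let $\mu=\ord_Ys$. The functions $y_i$ are \'etale coordinates at $x$ and at a general point of $Y$. Hence $D^\alpha(s/s_0^j)$ does not vanish on $Y$ for some $\alpha$ with $|\alpha|=\mu$. By Lemma \ref{Hasse},
$$
s'=(gJ)^{2\mu}s_0^jD^\alpha(s/s_0^j)\in R_{j+(4n+8)\mu}.
$$
Since $s'$ does not vanish on $Y\subset B_\delta(x)$, we get $\ord_xs-\mu\le\ord_xs'<\delta(j+(4n+8)\mu)$.
\end{proof}

\begin{Lemma}\label{span}
Let $\Lambda\subset X$ be a finite set, and let $\sigma_i\in R_{j_i}$, $i=1,\dots,n$, form a system of parameters at each point of $\Lambda$. There is an integer $j_0$ such that, for all positive integers $b_i$ and all $j\ge j_0+\sum b_ij_i$, both $R_j$ and $H^0(X,K_X+jA)$ surject onto
$$
\bigoplus_{y\in\Lambda}\cO_{X,y}/(\sigma_1^{b_1},\dots,\sigma_n^{b_n}).
$$
\end{Lemma}

\begin{proof}
By Serre vanishing, both spaces surject onto $\bigoplus_y\cO_{X,y}/(\sigma_1,\dots,\sigma_n)$ for $j\ge j_0$. Filter the target by the powers of $(\sigma_1,\dots,\sigma_n)$. The graded pieces are generated by the monomials $\sigma^\beta$ with $\beta_i<b_i$, and these have degree at most $j-j_0$.
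\end{proof}

\begin{Lemma}\label{degree}
Set $c=c(\delta)$. Let $Y\subset B_\delta(x)$ be an irreducible subvariety containing $x$ which is a component of $B_{\delta+c}(x)$. Then $\deg Y\le(n\delta+c)^n$.
\end{Lemma}

\begin{proof}
Let $d=\dim Y$ and $r=n-d$. For $l$ divisible enough choose $\sigma_1,\dots,\sigma_r\in V_l(\delta+c,x)$ such that $Y$ is a component of their zero locus. By Lemma \ref{order} we have $\ord_Y\sigma_i\ge l$. General sections $\tau_1,\dots,\tau_d\in R_1$ cut $Y$ transversally in a set $\Lambda$ of $\deg Y$ smooth points, and at these points the $\sigma_i$ and the $\tau_i$ form a system of parameters.

Let $b$ be a positive integer and $j=j_0+nlb$. By Lemma \ref{span}, applied with the powers $\sigma_i^b$ and $\tau_i^{lb}$, the space $R_j$ surjects onto
$$
\bigoplus_{y\in\Lambda}\cO_{X,y}/\bigl(I_Y^{lb}+(\tau_1^{lb},\dots,\tau_d^{lb})\bigr),
$$
whose length is at least $\deg Y\cdot(lb)^n/r!$. By Lemma \ref{order} the kernel contains all sections of order at least $\delta j+clb$ at $x$. Therefore
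$$
\deg Y\cdot\frac{(lb)^n}{r!}\le\binom{\delta j+clb+n}{n},
$$
and we let $b$ go to infinity.
\end{proof}

A first consequence is that every polarization gives rise to an admissible one, in a uniform way. In characteristic zero this kind of statement is due to Demailly \cite{De}.

\begin{Proposition}\label{veryample}
There is an integer $m$, depending only on $n$, such that for every ample Cartier divisor $L$ on a smooth projective variety $X$ of dimension $n$ over $k$ the pair $\bigl(X,\,m(K_X+(n+2)L)\bigr)$ is admissible.
\end{Proposition}

\begin{proof}
By the Cone Theorem $N=K_X+(n+2)L$ is ample, and clearly $mN-K_X$ is ample for all $m\ge1$. It is enough to bound the least $m$ such that $A=mN$ is very ample, since we can then pass to a common multiple. We may assume $m\ge4$.

The divisor $(m-1)N=K_X+(m-2)N+(n+2)L$ is not very ample. By Theorem \ref{MS} there is a point $x$ with $\epsilon((m-2)N;x)\le2n$, so that $\epsilon(A;x)\le4n$. Thus some curve $C$ through $x$ satisfies $A\cdot C<5n\mult_xC$, and this curve lies in $B_{5n}(x)$.

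Set $\delta_0=5n$ and $\delta_{i+1}=\delta_i+c(\delta_i)$. The numbers $\dim_xB_{\delta_i}(x)$, $i=0,\dots,n$, form a non-decreasing sequence in $\{1,\dots,n\}$, so two consecutive ones are equal. Lemma \ref{degree} then gives a subvariety $Y$ of dimension $d\ge1$ whose degree is bounded in terms of $n$. Since $\deg Y=m^dN^d\cdot Y\ge m$, we are done.
\end{proof}

\section{Fibrations}\label{fibrations}

In this section and in the next one we fix a sequence of admissible pairs $(X_i,A_i)$ of dimension $n$, over algebraically closed fields $k_i$ of characteristic $p_i\to\infty$. We also fix a non-principal ultrafilter on the set of indices. A statement holds for \emph{almost all} $i$ if it holds on a member of the ultrafilter. A number is called \emph{fixed} if it does not depend on $i$. We usually omit the index $i$.

Let $\U$ be an algebraically closed extension of $k$ of infinite transcendence degree, and let $x\in X(\U)$ be a generic point over $k$. We identify the function field $F=k(X)$ with $k(x)\subset\U$, and we apply Section \ref{baseloci} to $X_\U$.

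For fixed $\delta$ the number $\dim_xB_\delta(x)$ takes the same value $d(\delta)$ for almost all $i$. Let $d$ be the maximum of the non-decreasing function $d(\delta)$, and fix $\delta_0$ with $d(\delta_0)=d$. Set $r=n-d$ and $c=c(\delta_0)$, and let $Y$ be a $d$-dimensional component of $B_{\delta_0}(x)$ through $x$. For every fixed $\delta\ge\delta_0$ and almost all $i$, the variety $Y$ is a component of $B_\delta(x)$. In particular, by Lemma \ref{degree},
\begin{equation}\label{bounded}
\deg Y\le(n\delta_0+c)^n\quad\text{for almost all }i.
\end{equation}

Let $y\in Y(\U)$ be a generic point of $Y$ over the algebraic closure of $k(x)$. It specializes to $x$, so it is a generic point of $X$ over $k$. Hence there is an automorphism $\phi$ of $\U$ over $k$ with $\phi(x)=y$.

\begin{Lemma}\label{unique}
Fix $\delta\ge\delta_0$. For almost all $i$ we have $\phi(Y)=Y$, the variety $Y$ is smooth at $x$, and $B_\delta(x)$ coincides with $Y$ near $x$.
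\end{Lemma}

\begin{proof}
Let $\delta'=\delta_0+c\delta$. By Lemma \ref{order}, the sections in $V_j(\delta',x)$ have order at least $\delta j$ along $Y$, so they belong to $V_j(\delta,y)$. Therefore
$$
\phi(Y)\subset\phi(B_\delta(x))=B_\delta(y)\subset B_{\delta'}(x).
$$
For almost all $i$ the variety $Y$ is a component of $B_{\delta'}(x)$. By the choice of $y$, near $y$ the set $B_{\delta'}(x)$ is then equal to $Y$ and is smooth. Since $\phi(Y)$ is irreducible of dimension $d$ and contains $y$, we get $\phi(Y)=Y$, and $B_\delta(y)=Y$ near $y$. Now apply $\phi^{-1}$.
\end{proof}

The following Proposition excludes inseparable families.

\begin{Proposition}\label{separable}
For almost all $i$ there is a field $E$, with $k\subset E\subset F$, such that $Y$ comes from a geometrically integral subvariety $Y_E\subset X_E$ and $x$ is a generic point of $Y$ over $E$. In particular $F=E(Y_E)$ is a regular extension of $E$ of transcendence degree $d$.
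\end{Proposition}

\begin{proof}
Let $\fm$ be the maximal ideal of $\cO=\cO_{X_\U,x}$, and let $\tau_1,\dots,\tau_d\in R_1$ restrict to a regular system of parameters of $Y$ at $x$. Fix an integer $N\ge1$ and set $\mathfrak c=(\tau_1,\dots,\tau_d)+\fm^N$. We claim that
\begin{equation}\label{slice}
R_{2n+4}\longrightarrow\cO/\mathfrak c\quad\text{is surjective for almost all }i.
\end{equation}

Fix $\delta\ge\max\{\delta_0,2n(N+n)\}$. By Lemma \ref{unique}, for $l$ divisible enough there are $\sigma_1,\dots,\sigma_r\in V_l(\delta,x)$ which form a system of parameters at $x$ together with the $\tau_i$. Let $q$ be a power of $p$ and let $b=\lceil q(N+n)/(\delta l)\rceil$. The Frobenius power $\mathfrak c^{[q]}$ contains $\tau_i^q$ and $\fm^{q(N+n)}$, hence also $\sigma_i^b$. Let $j_0$ be as in Lemma \ref{span}. For large $q$ we have
$$
j_0+dq+rlb\le j_0+rl+\bigl(d+\tfrac12\bigr)q\le(n+1)q,
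$$
so $H^0(K_X+q(n+1)A)$ surjects onto $\cO/\mathfrak c^{[q]}$. As in \cite{MS}, we apply the trace of the $q$-th power Frobenius map. It is a surjection of sheaves onto $\omega_X\otimes\cO_X((n+1)A)$, and it sends multiples of $\mathfrak c^{[q]}$ to multiples of $\mathfrak c$. Thus $H^0(K_X+(n+1)A)$ surjects onto $\cO/\mathfrak c$, and \eqref{slice} follows from \eqref{free}.

\medskip
Consider now $W=V_{2n+4}(\delta_0,x)$. Its codimension in $R_{2n+4}$ is at most the fixed number $\kappa=\binom{(2n+4)\delta_0+n}{n}$. Let $\Sigma$ be the base scheme of $W$; it contains $Y$ and it is defined over $k(x)$. By \eqref{slice} with $N=\kappa+1$, the ring $\cO_{\Sigma,x}/\mathfrak c\,\cO_{\Sigma,x}$ has length at most $\kappa$. By Nakayama's lemma the same bound holds for $\cO_{\Sigma,x}/(\tau_1,\dots,\tau_d)$. It follows that $Y$ is a component of $\Sigma$, of multiplicity at most $\kappa$.

Let $\Sigma_0$ be the reduced irreducible component of $\Sigma$ over $k(x)$ which contains $Y$. Its geometric multiplicity is a power of $p$ and is at most $\kappa$. As $p>\kappa$ for almost all $i$, the scheme $\Sigma_0$ is geometrically reduced. Its geometric components are conjugate to $Y$ over $k(x)$, so they contain $x$ and lie in $B_{\delta_0}(x)$. By Lemma \ref{unique} they are all equal to $Y$. Hence $Y$ is defined over $k(x)$.

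\medskip
Let $E\subset k(x)$ be the smallest field of definition of $Y$ containing $k$. Since $\phi(Y)=Y$, we have $\phi(E)=E$. The point $y$ is generic on $Y$ over $E$, and so the same is true for $x=\phi^{-1}(y)$.
\end{proof}

By a general projection we embed $X$ in $\PP^{2n+1}_k$, with hyperplane class $A$. Let $\gamma_0,\dots,\gamma_M\in E$ be the coefficients of the Chow form of $Y_E\subset\PP^{2n+1}_E$. By \eqref{bounded} we may assume that $M$ is fixed and that $\gamma_0=1$. The field $E$ is finite over $k(\gamma_1,\dots,\gamma_M)$. Let $Z$ be the normalization in $E$ of the subvariety of $\PP^M_k$ with generic point $(\gamma_0:\dots:\gamma_M)$, and let $\lambda$ be the pull-back of $\cO(1)$ to $Z$; it is ample. We obtain a separable rational map
$$
\pi:X\dashrightarrow Z,\qquad\dim Z=r,
$$
whose geometric generic fibre has closure $Y$.

For a prime divisor $Q$ on a normal birational model of $Z$ we write $\ord_Q\gamma=\min_\mu\ord_Q\gamma_\mu$. We also write $\omega_E=\bigwedge^r\Omega_{E/k}$, and similarly for other function fields. The next Proposition says that the canonical class of $Z$ is made effective by an arbitrarily small multiple of $\lambda$. Wronskians are used in a similar way in \cite{Et}.

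\begin{Proposition}\label{base}
Fix a positive integer $\ell$. For almost all $i$ there are a positive integer $b$ and a non-zero $\theta\in\omega_E^{\otimes b\ell}$ such that
$$
\ord_Q\theta\ge b\ord_Q\gamma
$$
for every prime divisor $Q$ on every normal birational model of $Z$.
\end{Proposition}

\begin{proof}
If $r=0$ we take $\theta=1$. Assume $r\ge1$, set $z=\pi(x)\in Z(\U)$, and fix an integer $\delta\ge\delta_0$ with $\delta>(r+1)\ell$. We first prove that $\epsilon(\lambda;z)\ge\delta$.

Let $C\subset Z_\U$ be an irreducible curve through $z$. Let $G\subset X_\U$ be the irreducible variety of dimension $d+1$ swept out by the fibres over $C$. The map $\pi$ is smooth at $x$, and $G=\pi^{-1}(C)$ near $x$. Hence $\mult_xG=\mult_zC$, and the family of fibres over $C$ maps birationally onto $G$. The degree of a curve in the Chow variety equals the degree of the cycle which it sweeps out, so $\lambda\cdot C=\deg G$.

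Since $\dim_xB_\delta(x)=d$, some section $\sigma\in V_l(\delta,x)$ does not vanish on $G$. It cuts on $G$ an effective cycle of degree $l\deg G$, whose multiplicity at $x$ is at least $\delta l\mult_xG$. As $A$ is very ample, the degree is at least the multiplicity. This gives $\lambda\cdot C\ge\delta\mult_zC$, as claimed.

\medskip
It follows that for large $l$ the divisor $l\lambda$ separates $N$-jets at $z$, where $N=l(r+1)\ell$. On a smooth variety of dimension $r$, the bundle of $N$-jets of $l\lambda$ has rank $\rho=\binom{N+r}{r}$ and determinant
$$
\omega^{\otimes\rho N/(r+1)}\otimes\lambda^{\otimes l\rho}=(\omega^{\otimes\ell}\otimes\lambda)^{\otimes b},\qquad b=l\rho.
$$
Choose $\rho$ sections in $H^0(Z,l\lambda)$ whose $N$-jets at $z$ are independent. The wedge product of their jets has the form $\theta\otimes\gamma_0^b$, where $\theta\in\omega_E^{\otimes b\ell}$ is not zero and $\gamma_0$ is viewed as a section of $\lambda$. The same product can be formed at the generic point of $Q$, where the model is smooth and maps to $Z$; so it is regular there. The section $\gamma_0$ has order $-\ord_Q\gamma$ along $Q$, and the Proposition follows.
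\end{proof}

\section{Families in characteristic zero}\label{charzero}

We recall three results which hold over an algebraically closed field of characteristic zero.

\begin{theorem}[Weak semistable reduction, \cite{AK}]\label{AK}
Let $\cY_0\to T_0$ be a surjective morphism of projective varieties with geometrically integral generic fibre. There are a projective alteration $T\to T_0$, with $T$ smooth, and a projective modification $\cY'$ of the main component of $\cY_0\times_{T_0}T$, such that $f':\cY'\to T$ is flat and toroidal and has reduced fibres, and the toroidal boundary of $\cY'$ is the preimage of that of $T$. The variety $\cY'$ is normal and Gorenstein.
\end{theorem}

A torsion-free sheaf $\mathcal F$ on a smooth projective variety is \emph{weakly positive} if, for every ample divisor $G$ and every $u\ge1$, the sheaf $(\Sym^{uv}\mathcal F)^{**}\otimes\cO(vG)$ is generically generated by global sections for some $v\ge1$. The following extends a theorem of Viehweg.

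\begin{theorem}[{\cite[Theorem 4.13]{Ca}, \cite[Theorem 1.1]{Fn}}]\label{WP}
Let $f:V\to T$ be a surjective morphism of projective varieties with $V$ normal and $T$ smooth. Let $\Delta\ge0$ be a $\Q$-divisor such that $K_V+\Delta$ is $\Q$-Cartier and $(V,\Delta)$ is log canonical over the generic point of $T$. Then $f_*\cO_V(l(K_{V/T}+\Delta))$ is weakly positive for $l$ divisible enough.
\end{theorem}

The references assume that $(V,\Delta)$ is log canonical everywhere. To reduce to that case, take the crepant pull-back of $\Delta$ to a log resolution. Replace its negative coefficients by $0$, and its coefficients greater than $1$, which belong to vertical divisors, by $1$. The new direct image is a subsheaf of the old one, of the same rank.

\begin{theorem}[\cite{BCHM}]\label{MMP}
Let $V$ be a smooth projective variety of dimension $d$, let $H$ be a big and base point free divisor, and assume $a=a(V,H)>0$. Then $a$ is rational and $K_V+aH$ is $\Q$-effective. Moreover there are a birational morphism $\mu:V^\sharp\to V$ from a smooth projective variety, and a product $\Gamma$ of $d-1$ base point free divisors on $V^\sharp$, such that
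$$
\mu^*(K_V+aH)\cdot\Gamma=0\quad\text{and}\quad\mu^*H\cdot\Gamma>0.
$$
\end{theorem}

Indeed $aH$ is $\R$-linearly equivalent to a big klt boundary, so by \cite[Theorem 1.2 and Corollary 3.9.2]{BCHM} the divisor $K_V+aH$ becomes semiample on a minimal model. It is not big, so it defines a fibration with fibres of positive dimension. One takes for $\Gamma$ the pull-back of a complete intersection curve in a general fibre. The displayed relations show that $a$ is rational.

\medskip
We return to the sequence of Section \ref{fibrations}, and we assume $d\ge1$. The ultraproduct $\mathbf E$ of the fields $E_i$ has characteristic zero. Geometrically integral subvarieties of $\PP^{2n+1}$ of bounded degree are parametrized by an open subscheme of the Hilbert scheme which is of finite type over $\Z$ (see \cite[Corollaire 6.11]{Kl}). By \eqref{bounded}, the varieties $Y_{E_i}$ therefore define a geometrically integral subvariety $\mathbf Y\subset\PP^{2n+1}_{\mathbf E}$. Let $E_0\subset\mathbf E$ be its smallest field of definition. This field is finitely generated over $\Q$. It contains the Chow coordinates of $\mathbf Y$, which are the classes of the sequences $\gamma_\mu$.

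We apply Theorem \ref{AK} to a projective model of $\mathbf Y$ over $\overline\Q$, and then take a toroidal resolution $\cY\to\cY'$. All these data are defined over a number field. We obtain:
\begin{itemize}
\item[i)] a morphism $f:\cY\to T$ of smooth projective varieties over a number field, where the function field $E_1$ of $T$ is a finite extension of $E_0$;
\item[ii)] a morphism $h:\cY\to\PP^{2n+1}$ which maps the generic fibre $Y_1$ of $f$ birationally onto $\mathbf Y_{E_1}$;
\item[iii)] simple normal crossing divisors $D_T\subset T$ and $D=f^{-1}(D_T)_{\rm red}$ for which $f$ is log smooth.
\end{itemize}
Set $H=h^*\cO(1)$, and let $\omega$ be the determinant of the locally free sheaf $\Omega_\cY(\log D)/f^*\Omega_T(\log D_T)$. Since $f'$ has reduced fibres, $\omega$ is the pull-back of $K_{\cY'/T}$.

\begin{Proposition}\label{positivity}
Let $t>0$ be a rational number such that $K_{Y_1}+tH$ is $\Q$-effective. Then for some $\ell\ge1$ with $\ell t\in\Z$ there is a non-zero section $s\in H^0(\cY,\ell(\omega+tH))$ such that $\gamma_\mu s$ is regular for every $\mu$.
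\end{Proposition}

\begin{proof}
We may work on $\cY'$ and over $\overline\Q$. The morphism $f'$ is smooth outside a subset of codimension two, so Lemma \ref{Hasse} applies to it.

Choose $j$ such that $\mathbf Y$ is cut out by forms of degree $j$. Let $m_1,\dots,m_\rho$ be monomials of degree $j$ which give a basis of the space of such forms modulo the ideal of $\mathbf Y$. Every monomial $m$ of degree $j$ satisfies a relation $m=\sum_eu_{m,e}m_e$ on $\mathbf Y$, and the coefficients $u_{m,e}$ generate $E_0$. Hence the least divisor $P\ge0$ on $T$ which bounds the poles of all the $u_{m,e}$ is big.

Choose homogeneous coordinates $s_0,\dots,s_d$ whose relative Jacobian $J$ is not zero. By the Wronskian criterion there are multi-indices $\alpha_1,\dots,\alpha_\rho$ such that
$$
w=J^{\,1+2\sum|\alpha_{e'}|}\,s_0^{j\rho}\,\det\bigl(D^{\alpha_{e'}}(m_e/s_0^j)\bigr)_{e,e'}\neq0.
$$
By Lemma \ref{Hasse}, $w$ is a regular section of a combination of $K_{\cY'/T}$ and $H$ with positive coefficients. Replacing $m_e$ by $m$ in the determinant, we see that $u_{m,e}w$ is regular as well. Since $f'$ is flat, the divisor of $w$ is at least $f'^*P$. Thus
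$$
K_{\cY'/T}+\beta H\sim_\Q f'^*G+\Theta
$$
for some rational $\beta>0$, some ample $\Q$-divisor $G$ on $T$ and some $\Q$-divisor $\Theta\ge0$.

Let $\nu>0$ be a rational number so small that $(Y_1,\nu\Theta_{|Y_1})$ is klt and $t'=(1+\nu)t-\nu\beta$ is positive. Let $\Delta$ be the sum of $\nu\Theta$ and of a general effective $\Q$-divisor $\Q$-linearly equivalent to $t'H$. Then $(\cY',\Delta)$ is log canonical over the generic point of $T$, and
$$
K_{\cY'/T}+\Delta+\nu f'^*G\sim_\Q(1+\nu)(K_{\cY'/T}+tH).
$$
For divisible $l$ the sheaf $f'_*\cO(l(K_{\cY'/T}+\Delta))$ is non-zero by assumption. It is weakly positive by Theorem \ref{WP}, and it is reflexive because $f'$ is flat. Using the multiplication maps from its symmetric powers, we find that $K_{\cY'/T}+\Delta+\frac\nu2f'^*G$ is $\Q$-effective. Therefore
$$
(1+\nu)(K_{\cY'/T}+tH)-\tfrac\nu2f'^*G
$$
is $\Q$-effective. Finally, a large multiple of $G$ has a non-zero section which cancels the poles of all the $\gamma_\mu$.
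\end{proof}

We now go back to characteristic $p$. A compositum of $\mathbf E$ and $E_1$ over $E_0$ is a finite extension of $\mathbf E$. It is therefore the ultraproduct of field extensions $E_i'/E_i$ of a fixed degree $g$, and $g<p_i$ for almost all $i$. We spread out the data i)--iii) over $\Z[1/N]$ for a suitable $N$, keeping the same notation. The generic point of $T$ is then represented by points $\Spec E_i'\to T$, and any given dense open subset of $T$ contains almost all of them.

For almost all $i$, the fibre $Y'$ of $f$ over $\Spec E'$ is smooth and projective, it is disjoint from $D$, and $h$ maps it birationally onto $Y_E\otimes_EE'$. Its function field is $F'=F\otimes_EE'$, a separable extension of $F$ of degree $g$.

\begin{Proposition}\label{lift}
\begin{itemize}
\item[i)] Fix a rational number $t>0$ such that $K_{Y_1}+tH$ is $\Q$-effective. Then $K_X+tA$ is $\Q$-effective for almost all $i$.
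\item[ii)] For almost all $i$ and every rational $t$, if $K_X+tA$ is $\Q$-effective, then so is $K_{Y'}+tH$.
\end{itemize}
\end{Proposition}

\begin{proof}
The extensions $F'/F$, $E'/E$ and $F'/E'$ are separable, so
\begin{equation}\label{wedge}
\omega_F\otimes_FF'=\omega_{F'}=\omega_{F'/E'}\otimes_E\omega_E.
\end{equation}
The rational map $Y'\dashrightarrow X$ is a morphism, being induced by $h$. Pluricanonical forms on $X$ pull back injectively to pluricanonical forms on $Y'$ over $k$, and $\omega_{Y'/k}\cong\omega_{Y'/E'}$. This proves ii).

\medskip
To prove i), take $\ell$ and $s$ as in Proposition \ref{positivity}, and enlarge $N$ so that all the sections $\gamma_\mu s$ spread out. For almost all $i$ the restriction of $s$ to $Y'$ is not zero. For this fixed $\ell$ let $b$ and $\theta$ be as in Proposition \ref{base}. By \eqref{wedge},
$$
\Xi=s^b\otimes\theta
$$
is a non-zero rational section of $b\ell(K_X+tA)$ with coefficients in $F'$. Let $P$ be a prime divisor of $X$, with local ring $\cO_P$, and let $\cO'\subset F'$ be a valuation ring over $\cO_P$. We claim that $\Xi$ has coefficients in $\cO'$, with respect to a local generator at $P$. Granting this for all $P$ and $\cO'$, the norm of $\Xi$ is a non-zero section of $gb\ell(K_X+tA)$, as required.

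By properness, the generic point of $Y'$ extends to a morphism $\xi:\Spec\cO'\to\cY$. The composite $h\circ\xi$ is the natural map $\Spec\cO'\to X\subset\PP^{2n+1}$, so $\xi^*H$ is the pull-back of $A$. Near the image of $\xi$, the sheaf $\omega$ is generated by the class of a logarithmic $d$-form $\psi$. Hence, after trivializing $A$ at $P$,
$$
s=\varphi\cdot(\xi^*\psi)^{\otimes\ell},\qquad\text{with }\gamma_\mu\varphi\in\cO'\text{ for all }\mu.
$$
In particular $\varphi\in\cO'$, because $\gamma_0=1$.

Assume first that $\ord_P$ is trivial on $E$. Then $\cO'$ contains $E'$ and is unramified over $\cO_P$. The morphism $\xi$ factors through $Y'$, so $\xi^*\psi$ is a regular form. Write $\theta=v\,(dz_1\wedge\dots\wedge dz_r)^{\otimes b\ell}$ with $v,z_1,\dots,z_r\in E\subset\cO_P$. All the factors of $\Xi$ are regular, and the claim holds.

Assume now that $\ord_P$ is not trivial on $E$. The residue field of its restriction has transcendence degree at least $(n-1)-d=r-1$ over $k$. By Zariski's lemma \cite[Lemma 2.45]{KM}, this restriction is a multiple of $\ord_Q$ for a prime divisor $Q$ on a normal model of $Z$. Choose \'etale coordinates $z_1,\dots,z_r$ at the generic point of $Q$ such that $z_1$ defines $Q$, and write $\theta=v\,(dz_1\wedge\dots\wedge dz_r)^{\otimes b\ell}$. Since $\ord_Qv\ge b\ord_Q\gamma$, we have $\varphi^bv\in\cO'$. Moreover
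$$
\Xi=\varphi^bv\,\Bigl(z_1\cdot\xi^*\psi\wedge\frac{dz_1}{z_1}\wedge dz_2\wedge\dots\wedge dz_r\Bigr)^{\otimes b\ell}.
$$
The form which multiplies $z_1$ is a product of logarithmic forms, so it is a logarithmic $n$-form on $\Spec\cO'$. As $g<p$, the extension $\cO_P\subset\cO'$ is tame. Hence a generator of $\omega_X(P)$ at $P$ also generates the module of logarithmic $n$-forms on $\Spec\cO'$. Since $z_1$ vanishes along $P$, the form in parentheses lies in $\omega_X\otimes\cO'$. This proves the claim.
\end{proof}

\section{Proofs}

\begin{proof}[Proof of Theorem \ref{main}]
Enumerate $\Q$, and let $S_i$ be the set of the first $i$ rational numbers. If the Theorem is false, there is a sequence of pairs $(X_i,L_i)$ of dimension $n$, in characteristic $p_i\ge i$, with $a(X_i,L_i)\ge\eta$ and $a(X_i,L_i)\notin S_i$. To reach a contradiction, we show that for \emph{every} sequence with $p_i\to\infty$ and $a(X_i,L_i)\ge\eta$, the threshold $a(X_i,L_i)$ is equal to a fixed rational number for almost all $i$.

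Let $m$ be as in Proposition \ref{veryample} and set $A=m(K_X+(n+2)L)$. For $t>0$ we have
\begin{equation}\label{change}
K_X+tA=(1+mt)\Bigl(K_X+\frac{m(n+2)t}{1+mt}\,L\Bigr).
\end{equation}
Hence $a(X,A)\ge\eta':=\eta/(m(n+2))$, and it is enough to prove that $a(X,A)$ is a fixed rational number for almost all $i$. We apply Section \ref{fibrations} to the admissible pairs $(X_i,A_i)$.

\medskip
Suppose that $d=0$. Then $Y=\{x\}$, $Z=X$ and $\lambda=A$. By Proposition \ref{base} the divisor $\ell K_X+A$ is $\Q$-effective for every fixed $\ell$ and almost all $i$. For $\ell>1/\eta'$ this is absurd. Thus $d\ge1$, and Section \ref{charzero} applies.

Let $a$ be the threshold $a(Y_1,H)$, computed over an algebraic closure of $E_1$. If $a<\eta'$, choose a rational $t$ with $\max\{a,0\}<t<\eta'$. Then $K_{Y_1}+tH$ is big, and Proposition \ref{lift} i) gives $a(X,A)\le t$ for almost all $i$, a contradiction. So $a\ge\eta'>0$. By Theorem \ref{MMP} the number $a$ is rational and $K_{Y_1}+aH$ is $\Q$-effective. By Proposition \ref{lift} i) again,
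\begin{equation}\label{effective}
K_X+aA\ \text{ is $\Q$-effective for almost all }i.
\end{equation}
In particular $a(X,A)\le a$.

\medskip
The morphism $\mu$ and the divisors defining $\Gamma$ in Theorem \ref{MMP} are defined over a finite extension of $E_1$. For almost all $i$ they specialize to data of the same kind on $Y'$, over a finite extension of $E'$, with the same intersection numbers. For such $i$ and every rational $t<a$ we have
$$
\mu^*(K_{Y'}+tH)\cdot\Gamma=(t-a)\,\mu^*H\cdot\Gamma<0.
$$
As $\Gamma$ is a product of base point free divisors, $K_{Y'}+tH$ is not $\Q$-effective. By Proposition \ref{lift} ii), neither is $K_X+tA$. Since $K_X+tA$ is big for $t>a(X,A)$, we conclude that $a(X,A)=a$ for almost all $i$.
\end{proof}

\bigskip

\begin{proof}[Proof of Theorem \ref{second}]
As above, it suffices to prove both statements for almost all members of an arbitrary sequence with $p_i\to\infty$ and $a(X_i,L_i)\ge\eta$. We keep the notation of the previous proof.

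Since $a=a(X,A)$, statement (1) follows from \eqref{change} and \eqref{effective}.

\medskip
To prove (2), note that $K_{Y_1}$ is not pseudo-effective, because $a>0$. By \cite{BDPP}, over a finite extension of $E_1$ there is a dominant and generically finite rational map $\PP^1\times V\dashrightarrow Y_1$. It is generically \'etale, since the characteristic is zero. For almost all $i$ it specializes to a generically \'etale rational map $\PP^1\times V'\dashrightarrow Y'$, defined over an extension of $E'$ of fixed degree, hence separable. The function field of $\PP^1\times V'$ is then a finite separable extension of $F$. It is also purely transcendental of degree one over a finitely generated extension of $k$. Therefore $X$ is separably uniruled.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} D. Abramovich and K. Karu. Weak semistable reduction in characteristic 0. {\em Invent. Math.} 139 (2000), 241--273.

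\bibitem{AI} F. Ambro and A. Ito. Successive minima of line bundles. {\em Adv. Math.} 365 (2020), 107045.

\bibitem{BLRT} R. Beheshti, B. Lehmann, E. Riedl and S. Tanimoto. Rational curves on del Pezzo surfaces in positive characteristic. {\em Trans. Amer. Math. Soc. Ser. B} 10 (2023), 407--451.

\bibitem{BCHM} C. Birkar, P. Cascini, C. D. Hacon and J. McKernan. Existence of minimal models for varieties of log general type. {\em J. Amer. Math. Soc.} 23 (2010), 405--468.

\bibitem{BW} C. Birkar and J. Waldron. Existence of Mori fibre spaces for 3-folds in char $p$. {\em Adv. Math.} 313 (2017), 62--101.

\bibitem{BDPP} S. Boucksom, J.-P. Demailly, M. P\u{a}un and T. Peternell. The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension. {\em J. Algebraic Geom.} 22 (2013), 201--248.

\bibitem{Ca} F. Campana. Orbifolds, special varieties and classification theory. {\em Ann. Inst. Fourier} 54 (2004), 499--630.

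\bibitem{De} J.-P. Demailly. A numerical criterion for very ample line bundles. {\em J. Differential Geom.} 37 (1993), 323--374.

\bibitem{DC} G. Di Cerbo. On Fujita's spectrum conjecture. {\em Adv. Math.} 311 (2017), 238--248.

\bibitem{EKL} L. Ein, O. K\"uchle and R. Lazarsfeld. Local positivity of ample line bundles. {\em J. Differential Geom.} 42 (1995), 193--219.

\bibitem{Et} A. Etesse. Geometric generalized Wronskians. Applications in intermediate hyperbolicity and foliation theory. arXiv:2108.02993.

\bibitem{Fn} O. Fujino. Notes on the weak positivity theorems. In {\em Algebraic varieties and automorphism groups}, Adv. Stud. Pure Math. 75 (2017), 73--118.

\bibitem{Fu92} T. Fujita. On Kodaira energy and adjoint reduction of polarized manifolds. {\em Manuscripta Math.} 76 (1992), 59--84.

\bibitem{Fu96} T. Fujita. On Kodaira energy of polarized log varieties. {\em J. Math. Soc. Japan} 48 (1996), 1--12.

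\bibitem{HL} J. Han and Z. Li. On Fujita's conjecture for pseudo-effective thresholds. {\em Math. Res. Lett.} 27 (2020), 377--396.

\bibitem{HK} J.-M. Hwang and J. Keum. Seshadri-exceptional foliations. {\em Math. Ann.} 325 (2003), 287--297.

\bibitem{Ji} X. Jiang. Boundedness and Kawamata--Viehweg vanishing for threefolds of Fano type in large characteristics. arXiv:2611.32354.

\bibitem{Kl} S. Kleiman. Les th\'eor\`emes de finitude pour le foncteur de Picard. SGA 6, Expos\'e XIII, Lecture Notes in Math. 225, Springer, 1971.

\bibitem{KM} J. Koll\'ar and S. Mori. {\em Birational geometry of algebraic varieties}. Cambridge Tracts in Mathematics 134, Cambridge University Press, 1998.

\bibitem{Laz} R. Lazarsfeld. {\em Positivity in algebraic geometry I}. Springer, 2004.

\bibitem{MS} M. Musta\c{t}\u{a} and K. Schwede. A Frobenius variant of Seshadri constants. {\em Math. Ann.} 358 (2014), 861--878.

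\bibitem{Sa} K. Sato. Boundedness of weak Fano threefolds with fixed Gorenstein index in positive characteristic. arXiv:2403.02596.

\end{thebibliography}
\end{document}
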